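\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\title{Deep-water waves: On the classification of the doubly-localized solutions of the nonlinear Schr{\"o}dinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We prove that the Peregrine and Akhmediev-Peregrine breathers are the only
doubly-localized disturbances of a uniform wavetrain that the focusing nonlinear
Schr{\"o}dinger equation admits. The solution is assumed only to be smooth and bounded,
with slope and excess intensity square integrable over space and time. As consequences,
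the Peregrine breather is the unique smallest disturbance of this kind, and the height of
every such disturbance obeys a sharp inequality.
\end{abstract}
\newpage

\section{Introduction}
Rogue waves on deep water are often modeled by solutions of the nonlinear Schr{\"o}dinger
equation (NSE) that depart from a uniform wavetrain only in a limited region of space and
for a limited time \cite{kps}. Vitanov, Chabchoub and Hoffmann \cite{vch} discuss the
standard examples. These are the Peregrine breather \cite{per} and the higher
Akhmediev-Peregrine breathers \cite{aek}, the first two of which amplify the carrier three
and five times.

Much is known about this hierarchy. Its members of arbitrary order $j$ have been constructed
by Darboux transformations \cite{aas,gll}, by determinants \cite{dgkm,oy}, by a modified
inverse scattering transform \cite{bm} and recently by a recurrence relation \cite{conte}.
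The fundamental breather of order $j$ has height $2j+1$ (see \cite{wywh} and the references
there). Integral relations, and their connection with the triangular numbers $j(j+1)/2$,
are studied in \cite{aca,aa}. All these results concern solutions that have been
constructed. They do not tell us whether the NSE has other rogue waves, for instance
non-rational ones, exponentially localized ones, or ones smaller than the Peregrine breather.

In this report we show that there are no others. We write the NSE as
$iu_t+u_{xx}+2(|u|^2-1)u=0$ and prove that \emph{every bounded smooth solution with}
\begin{equation}\label{loc}
\mathcal{I}(u)=\iint_{\R^2}\Big(|u_x|^2+(|u|^2-1)^2\Big)\,dx\,dt<\infty
\end{equation}
\emph{is a constant or a member of the multi-parameter Akhmediev-Peregrine hierarchy.}
We assume no ansatz, no symmetry, no pointwise rate of decay and no property of the
scattering data. To our knowledge no such classification has been available for the NSE.
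The closest result is that of Liu, Wei and Yang \cite{lwy}, who classified the lump-type
traveling waves of the KP-I equation. Condition (\ref{loc}) resembles the one under which
Brezis, Merle and Rivi{\`e}re \cite{bmr} found quantization for the Ginzburg-Landau
equation. Both works treat elliptic problems. For the NSE one must also exclude dispersive
radiation and essential spectral singularities. The latter do occur for slowly decaying
solutions on the zero background \cite{blm}.

The report is arranged as follows: (I) the model equation, its linear system and the
hierarchy of breathers (Section 2); (II) construction of a bounded Lax matrix for an
arbitrary solution that satisfies (\ref{loc}) (Section 3.1); (III) proof that this matrix is
rational in the spectral parameter (Sections 3.2 and 3.3); and (IV) the classification and
its consequences for the height of rogue waves (Section 4).

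\section{Model equation for deep-water wavetrains: linear system and Darboux transformation}
\subsection{Doubly-localized solutions and the linear system}
The envelope $A$ of a deep-water wavetrain with carrier wavenumber $k_0$ and frequency
$\omega_0$ is modeled by \cite{vch}
$$
i\Big(A_T+\frac{\omega_0}{2k_0}A_X\Big)-\frac{\omega_0}{8k_0^2}A_{XX}
-\frac12\omega_0k_0^2|A|^2A=0 .
$$
Let $a_0$ be the amplitude of the undisturbed wavetrain and $q_0=\sqrt2k_0^2a_0$. The substitution
\begin{equation}\label{scale}
A=a_0e^{2it}u(x,t),\qquad x=q_0\Big(X-\frac{\omega_0}{2k_0}T\Big),\qquad
t=-\frac{q_0^2\omega_0}{8k_0^2}T
\end{equation}
leads to
\begin{equation}\label{nse}
iu_t+u_{xx}+2nu=0,\qquad n=|u|^2-1 .
\end{equation}
We call a solution of Eq.~(\ref{nse}) \emph{doubly-localized} if it is smooth and bounded on
$\R^2$ and satisfies (\ref{loc}). This includes the constants of modulus one.

Below $|\cdot|$ is the Euclidean norm of vectors and of matrices, $\|\cdot\|$ is the operator
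norm, a star denotes the Hermitian conjugate, and $\sigma_3=\diag(1,-1)$. Eq.~(\ref{nse}) is
the compatibility condition of the system \cite{zs}
\begin{equation}\label{lax}
\psi_x=U\psi,\quad \psi_t=V\psi;\qquad U=-i\lambda\sigma_3+Q,\quad V=2\lambda U+W,
\end{equation}
$$
Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad
W=i\begin{pmatrix}n&u_x\\ \bar u_x&-n\end{pmatrix}.
$$
Condition (\ref{loc}) says that $W\in L^2(\R^2)$. Let $\Phi(x,t,\lambda)$ be the matrix
solution of (\ref{lax}) with $\Phi(0,0,\lambda)=I$. It is entire in $\lambda$ and has
determinant one. We write
$$
\lambda=\alpha+i\beta,\qquad \rho^2=\lambda^2+1,\qquad U_0=U|_{u=1},
$$
so that $U_0^2=-\rho^2I$. The choice of the sign of $\rho$ will not matter. We shall work with the system
\begin{equation}\label{com}
R_x=[U,R],\qquad R_t=[V,R],
\end{equation}
whose solutions are $R=\Phi R(0,0)\Phi^{-1}$.

One elementary estimate will be used repeatedly. If $Y'=[Z,Y]+Z_1$ along a segment, then
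\begin{equation}\label{trans}
\big|\,|Y|'\,\big|\le\|Z+Z^*\|\,|Y|+|Z_1| .
\end{equation}
The matrices $Q$ and $W$ are anti-Hermitian, and therefore
\begin{equation}\label{herm}
U+U^*=2\beta\sigma_3,\qquad (V-4\alpha U)+(V-4\alpha U)^*=4i\beta Q .
\end{equation}
For bounded $u$ and bounded $\lambda$, the norm of a solution of (\ref{com}) thus changes by
at most a factor $e^{Cd}$ over a distance $d$.

\subsection{Darboux transformation and the hierarchy of breathers}
We need the classical Darboux transformation \cite{ms} at $\lambda=i$. Let $u$ solve
Eq.~(\ref{nse}), let $\varphi\neq0$ be a vector solution of (\ref{lax}) at $\lambda=i$, and put
\begin{equation}\label{darb}
P=\frac{\varphi\varphi^*}{|\varphi|^2},\qquad
G=I-P+\frac{\lambda-i}{\lambda+i}P,\qquad \hat u=u+4P_{12}.
\end{equation}
Then $\hat u$ solves Eq.~(\ref{nse}), and for $\lambda\ne-i$ the map $\psi\mapsto G\psi$ sends
solutions of (\ref{lax}) for $u$ to solutions for $\hat u$.

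The first equation of (\ref{lax}) gives $\partial_x\log|\varphi|^2=4P_{11}-2$ and
$\partial_xP_{11}=2\re(\bar uP_{12})+4|P_{12}|^2$. In addition $|P_{12}|\le1/2$. Hence
\begin{equation}\label{inc}
|\hat u|^2=|u|^2+\partial_x^2\log|\varphi|^2,\qquad |\hat u-u|\le2 .
\end{equation}
Let $\varphi^\perp=(-\bar\varphi_2,\bar\varphi_1)^T$. If $\psi$ is a solution at $\lambda=i$ with
$\det(\varphi,\psi)=1$, then
\begin{equation}\label{back}
\hat\chi=G(i)\psi=\varphi^\perp/|\varphi|^2
\end{equation}
is a solution at $\lambda=i$ for $\hat u$. Its projector is $I-P$, so the transformation
(\ref{darb}) of $\hat u$ by means of $\hat\chi$ returns $u$.

Let $\cB_0$ be the set of constants of modulus one. Let $\cB_{j+1}$ be the set of the
transforms (\ref{darb}) of elements of $\cB_j$ by means of an \emph{unbounded} $\varphi$.
This repeated transformation at $\lambda=i$ is the usual way to generate the hierarchy
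\cite{gll}, and we call the elements of $\cB_j$ the \emph{Akhmediev-Peregrine breathers of order}
$j$. For example, let
$$
z=x+2it .
$$
For $u=1$ and $\varphi=(\frac12+z,\frac12-z)^T$ one obtains the Peregrine breather
\begin{equation}\label{pere}
\hat u=-1+\frac{4+16it}{1+4x^2+16t^2}.
\end{equation}
Every unbounded solution at $\lambda=i$ for $u=1$ is a multiple of a translate of this
$\varphi$. Thus $\cB_1$ consists of the translates of (\ref{pere}) multiplied by constant phases.

\section{Doubly-localized solutions. The bounded Lax matrix. Its dependence on the spectral parameter}
In this section $u$ is an arbitrary doubly-localized solution. We shall find a solution of
(\ref{com}) that is rational in $\lambda$. In the theory of finite-gap solutions the
existence of such a matrix is the starting assumption \cite{gh}. Here it has to be deduced from (\ref{loc}).

\subsection{Construction of the Lax matrix from lines on which the wavetrain is almost uniform}
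The first lemma is a form of the well-known persistence of exponential dichotomies
\cite{cop}. We give the proof because the dependence on $\varepsilon$ matters.

\begin{lemma}\label{l1}
Let $J$ be a constant traceless $2\times2$ matrix with $J^2=I$ and $|J|\le k$. Let
$\Lambda\in\C$ with $\varepsilon=|\re\Lambda|>0$, and let $E(s)$, $s\in\R$, be continuous and traceless. If
$$
\delta=\min\big(\varepsilon^{-1/2}\|E\|_{L^2},\ \varepsilon^{-1}\|E\|_{L^\infty}\big)
$$
is less than a constant $\delta_0(k)>0$, then $Y'=[\Lambda J+E,Y]$ has a traceless solution with
$$
Y^2=I,\qquad \sup|Y-J|\le C_k\delta,\qquad \|Y-J\|_{L^2}\le C_k\varepsilon^{-1}\|E\|_{L^2}.
$$
Every bounded traceless solution is a constant multiple of $Y$. If the data depend
holomorphically on a parameter, so does $Y$.
\end{lemma}
\begin{proof}
After changing the signs of $\Lambda$ and $J$ if necessary, and after a conjugation with condition
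number at most $C_k$, we have $\re\Lambda=\varepsilon$ and $J=\sigma_3$. Put
$Y=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ with $a=\sqrt{1-bc}$. This matrix is a solution if
\begin{align*}
b(s)&=-2\int_s^\infty e^{2\Lambda(s-s')}(E_{11}b-E_{12}a)\,ds',\\
c(s)&=2\int_{-\infty}^s e^{2\Lambda(s'-s)}(E_{21}a-E_{11}c)\,ds' .
\end{align*}
We have $\int e^{-2\varepsilon|s-s'|}|E(s')|\,ds'\le\delta$. For small $\delta$ the right-hand sides
therefore define a contraction on the set $\sup|b|,\sup|c|\le1/2$. The uniform estimate and the
holomorphic dependence follow from the iteration. The $L^2$ estimate follows from Young's inequality.

Let $y_\pm\neq0$ solve $y'=(\Lambda\sigma_3+E)y$ with $Yy_\pm=\pm y_\pm$. These vectors stay
close in direction to the two coordinate axes, and $|\int_0^s|E|\,|\le\delta(1+\varepsilon|s|)$. Hence
$$
\log|y_\pm(s)|=\pm\varepsilon s+O(1+\delta\varepsilon|s|).
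$$
The traceless solutions are spanned by $Y$ and the two matrices $y\,(-y_2,y_1)$ with $y=y_\pm$,
whose norms are $|y_\pm|^2$. At each end of the line one of these two grows and the other decays.
A bounded solution therefore contains neither.
\end{proof}

Since (\ref{loc}) does not control $u_t$, we smooth $u$ in $x$. Fix $\eta\in C_c^\infty(\R)$ with
$\int\eta=1$, and let $\tilde u=\eta*u$ be the convolution in $x$. By Eq.~(\ref{nse}),
$\tilde u_t=i\eta'*u_x+2i\eta*(nu)$. Hence the function
$$
e=|u_x|^2+n^2+|u-\tilde u|^2+|\tilde u_x|^2+|\tilde u_t|^2
$$
is integrable over $\R^2$. For a horizontal line ($t$ constant) or a vertical line ($x$ constant)
$\ell$ we put $e(\ell)=\int_\ell e$.

The function $|\tilde u|-1$ has $H^1(\ell)$ norm at most $Ce(\ell)^{1/2}$. If $e(\ell)$ is small,
then $|\tilde u|\ge1/2$ on $\ell$. We can then write $\tilde u=|\tilde u|\exp(i\theta)$ and
$\Gamma=\exp(i\theta\sigma_3/2)$ on $\ell$, with $|\theta'|+|u\exp(-i\theta)-1|\le C\sqrt e$.
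Along $\ell$, the equation (\ref{com}) for $\Gamma^{-1}R\Gamma$ takes the form of Lemma \ref{l1} with $J=U_0/(i\rho)$ and
\begin{equation}\label{rates}
\begin{array}{lll}
\Lambda=i\rho, & |E|\le C\sqrt e & \text{on a horizontal line},\\[2pt]
\Lambda=2i\lambda\rho, & |E|\le C(1+|\lambda|)\sqrt e & \text{on a vertical line}.
\end{array}
\end{equation}
If $\rho\neq0$ and $\lambda\rho$ are both real, then $\lambda$ is real. Thus for each
$\lambda\notin\R\cup\{\pm i\}$ at least one of the two directions has $\varepsilon=|\re\Lambda|>0$.
In particular, the vertical lines serve on the segment between $-i$ and $i$, which belongs to
the continuous spectrum of the spatial problem.

We call a line with $\varepsilon>0$ \emph{good} if $e(\ell)<c_0\min(1,\varepsilon)$, where $c_0$ is so small that
$|\tilde u|\ge1/2$ on $\ell$ and Lemma \ref{l1} applies. On a good line we obtain a solution
$R_\ell=i\rho\,\Gamma Y\Gamma^{-1}$ with $R_\ell^2=-\rho^2I$ and
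\begin{equation}\label{online}
\sup_\ell|R_\ell|\le|U_0|+C|\rho|\,\big(e(\ell)/\varepsilon\big)^{1/2}.
\end{equation}
The constants $c_0$ and $C$ depend on $\lambda$ only through an upper bound for $|U_0/\rho|$ and, for
vertical lines, an upper bound for $|\lambda|$.

\begin{lemma}\label{l2}
For each $\lambda\notin\R\cup\{\pm i\}$ the system (\ref{com}) has exactly one bounded traceless
solution such that
$$
R^2=-\rho^2I,\qquad R-U\in L^2(\R^2).
$$
It equals $R_\ell$ on every good line. It is holomorphic in $\lambda$, and $R(\bar\lambda)=-R(\lambda)^*$.
\end{lemma}
\begin{proof}
In this proof the constants may depend on $\lambda$. Choose a direction with $\varepsilon>0$.
Since $e$ is integrable, the lines of this direction that are not good form a set of finite
measure. Every line of this direction thus lies within a fixed distance of a good one.

Take a good line $\ell$ and extend $R_\ell$ to a solution $R$ of (\ref{com}) on $\R^2$. Let
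$\tilde U$ be $U$ with $u$ replaced by $\tilde u$, and let $S=R-\tilde U$. Lemma \ref{l1} gives
$\|S\|^2_{L^2(\ell)}\le Ce(\ell)$. Further,
$$
S_x=[U,S]+[U,\tilde U]-\tilde U_x,\qquad S_t=[V,S]+[V,\tilde U]-\tilde U_t ,
$$
and the terms that do not contain $S$ are bounded by $C\sqrt e$. Let $\ell'$ be a parallel
line at distance $d$. By (\ref{trans}),
\begin{equation}\label{move}
\begin{aligned}
\sup_{\ell'}|R|&\le \exp(Cd)\sup_\ell|R|,\\
\|S\|_{L^2(\ell')}&\le \exp(Cd)\big(\|S\|_{L^2(\ell)}+C\sqrt d\,\big).
\end{aligned}
\end{equation}
If $\ell'$ is good, the first inequality and Lemma \ref{l1} give $R=\pm R_{\ell'}$ on $\ell'$. The
second inequality excludes the minus sign, because $\tilde U\notin L^2(\ell')$.

Hence on all good lines $\ell'$ of this direction $R$ is uniformly bounded and
$\|S\|^2_{L^2(\ell')}\le Ce(\ell')$. On each of the remaining lines we apply (\ref{move}) from a
good line nearby. It follows that $R$ is bounded on $\R^2$ and that the $L^2$ norms of $S$ on
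the remaining lines are uniformly bounded. Those lines form a set of finite measure, so
$S\in L^2(\R^2)$ and $R-U\in L^2(\R^2)$.

Any other bounded traceless solution with square $-\rho^2I$ is $\pm R$ by Lemma \ref{l1}, and
$-R-U\notin L^2(\R^2)$. This proves uniqueness. In particular both directions give the same
$R$ when both are available. A line with sufficiently small $e(\ell)$ is good for all nearby
values of $\lambda$, so $R$ is holomorphic in $\lambda$. The symmetry follows from uniqueness, since
$U(\bar\lambda)=-U(\lambda)^*$ and $V(\bar\lambda)=-V(\lambda)^*$.
\end{proof}

\subsection{Continuation across the real axis: The absence of radiation}
As $\beta\to0$, good lines can be guaranteed only at distances of order $1/\beta$. By (\ref{herm}),
however, $|R|$ changes at a rate of order $\beta$. The two effects balance.

\begin{lemma}\label{l3}
For every $(x,t)$ the matrix $R$ extends holomorphically to $\C\setminus\{\pm i\}$, and
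$|R|\le C|\lambda|$ for $|\lambda|\ge2$.
\end{lemma}
\begin{proof}
Let $\alpha$ range over a bounded interval and let $\beta\downarrow0$. The function
$\lambda\sqrt{1+\lambda^2}$ is real on the real axis and has derivative at least one there.
Hence vertical lines have $\varepsilon\ge\beta$ for small $\beta$. Fix $\gamma>0$. There is
$x_\beta\in[\gamma/\beta,2\gamma/\beta]$ such that the line $x=x_\beta$ satisfies
$$
e(\ell)\le\frac\beta\gamma\iint_{x\ge\gamma/\beta}e\,dx\,dt=o(\beta).
$$
By (\ref{online}), $|R(x_\beta,0,\lambda)|\le|U_0|+o(1)$. By (\ref{trans}) and (\ref{herm}), moving
along $t=0$ to the origin multiplies $|R|$ by at most $\exp(4\gamma)$. Since $\gamma$ is arbitrary and
$|U_0|^2=2|\lambda|^2+2$, we obtain
$$
|R(0,0,\lambda)|^2\le2(\alpha^2+1)+o(1)
$$
uniformly in $\alpha$. At the origin it follows that
$$
|R(\lambda)-R(\bar\lambda)|^2=|R+R^*|^2=2|R|^2-4\re\rho^2\longrightarrow0 .
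$$
Thus $R(0,0,\cdot)$ is locally bounded near the real axis and has no jump across it. By
Morera's theorem it is holomorphic there. Conjugation by $\Phi$ gives the same at every $(x,t)$.

For the growth estimate it suffices to take $\beta>0$ and $|\lambda|\ge2$. Suppose first that
$\beta\ge\beta_0$, where $\beta_0$ is a large constant depending on $\sup|u|$. Then Lemma \ref{l1}
applies on every horizontal line with $\Lambda=-i\lambda$, $J=\sigma_3$ and $E=Q$. As $R$ is
bounded, $R=\pm i\rho Y$, and so $|R|\le C|\lambda|$.

Now let $0<\beta\le\beta_0$. The matrix $U_0/\rho$ is bounded for $|\lambda|\ge2$. Writing
$\lambda=(\zeta-\zeta^{-1})/2$ and $\rho=(\zeta+\zeta^{-1})/2$ with $|\zeta|\ge3$, we find
$$
\frac{|\im\rho|}{\beta}=\frac{|\zeta|^2-1}{|\zeta|^2+1}\ge\frac45 .
$$
Hence all horizontal lines with $e(\ell)\le c\beta$ are good, and $|R|\le C|\lambda|$ on them.
Here $c$ and $C$ do not depend on $\lambda$. By Chebyshev's inequality every point is within a
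time $C/\beta$ of such a line. We join the point to the line in the direction $dx/dt=-4\alpha$.
By (\ref{trans}) and the second identity in (\ref{herm}), $|R|$ changes on the way by at most the
factor $\exp(4C\sup|u|)$.
\end{proof}

\subsection{The branch points: Reduction to an ordinary differential equation in the complex plane}
It remains to exclude essential singularities at $\pm i$. We use the fact that the combination
$(\partial_t-2\lambda\partial_x)\psi=W\psi$ of the equations (\ref{lax}) is a Cauchy-Riemann system
with a square integrable coefficient. The first step below is a matrix version of the similarity
principle for such systems \cite{vek}.

\begin{lemma}\label{l4}
The singularities of $R$ at $\lambda=\pm i$ are at most poles.
\end{lemma}
\begin{proof}
Let $0<|\lambda-i|\le1/2$. We shall prove that $|R(0,0,\lambda)|\le C|\rho|^{-N}$ for some $N$.
This suffices, by the symmetry of $R$ and conjugation by $\Phi$. The constants $C$, $N$, $r_0$ and $r_1$
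below do not depend on $\lambda$.

\emph{Step 1: a holomorphic system.} We use $w=x+2\lambda t$ as a complex coordinate on $\R^2$.
This change of variables and its inverse are bounded uniformly in $\lambda$. Since
$\partial_t-2\lambda\partial_x=-4i\beta\partial_{\bar w}$, we have
$$
\partial_{\bar w}\Phi=\Omega\Phi,\qquad \Omega=\frac{iW}{4\beta}\in L^2 .
$$
Choose $r_0$ so that $\|\Omega\|_{L^2(|w|>r_0)}$ is small. In the variable $\zeta=r_0/w$ the
coefficient becomes $\tilde\Omega=-r_0\bar\zeta^{-2}\Omega$, which has the same small $L^2$ norm on $|\zeta|<1$.
We extend it by zero.

The Cauchy transform $\mathcal Cf=(\pi\zeta)^{-1}*f$ satisfies
$$
\partial_{\bar\zeta}\mathcal Cf=f,\qquad
\|\mathcal Cf\|_{L^8}+\|\nabla\mathcal Cf\|_{L^{8/5}}\le C\|f\|_{L^{8/5}}
$$
(see \cite[Ch.~4]{aim}). By H{\"o}lder's inequality and the contraction principle, the equation
$M=I+\mathcal C(\tilde\Omega M)$ has a solution with $\|M\|_{L^8}+\|\nabla M\|_{L^{8/5}}\le C$ on
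the unit disc. The equation defines $M$ for all $\zeta$. The function $\det M$ belongs to $W^{1,4/3}_{\rm loc}$, is entire
because $\tr\tilde\Omega=0$, and tends to one as $\zeta\to\infty$. Hence $\det M=1$ and $|M^{-1}|=|M|$.

As a function of $w$, the matrix $M$ solves $\partial_{\bar w}M=\Omega M$ for $|w|>r_0$ and is smooth
there by elliptic regularity. Let $\langle\cdot\rangle_r$ denote the mean over the annulus
$r<|w|<2r$. For $r\ge r_0$ the bounds on $M$ become
\begin{equation}\label{M}
\langle|M|^8\rangle_r^{1/8}\le Cr^{1/4},\qquad
\langle|\nabla M|^{8/5}\rangle_r^{5/8}\le Cr^{-3/4}.
\end{equation}
The matrix $H=M^{-1}\Phi$ is holomorphic in $w$ and has determinant one. Therefore
$$
L=H'H^{-1}=M^{-1}(UM-M_x),\qquad B=HR(0,0)H^{-1}=M^{-1}RM
$$
are holomorphic and traceless for $|w|>r_0$. They satisfy $B'=[L,B]$ and $B^2=-\rho^2I$.

By (\ref{M}), $\langle|L|\rangle_r\le Cr^{1/2}$. As $R$ is bounded, also
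$\langle|B|\rangle_r=O(r^{1/2})$ for each fixed $\lambda$. Thus the Laurent series of $L$ and $B$
contain no positive powers, and both matrices are holomorphic at $w=\infty$. The bound for $L$ is uniform in
$\lambda$, so the Cauchy estimates give
\begin{equation}\label{L}
\Big|L-L_0-\frac{L_1}{w}\Big|\le\frac{C}{|w|^2}\quad\text{for }|w|\ge r_1=4r_0,\qquad |L_0|+|L_1|\le C .
\end{equation}

\emph{Step 2: the first two coefficients.} We claim that
\begin{equation}\label{coef}
\det L_0=\rho^2,\qquad \tr(L_0L_1)=0 .
\end{equation}
In this step $\lambda$ is fixed. Let $\psi\ne0$ be a solution of (\ref{lax}) with $R\psi=i\rho\psi$.
Then $h=M^{-1}\psi$ is holomorphic, $h'=Lh$ and $Bh=i\rho h$. The eigenvalue $i\rho$ of $B$ is
simple, so it has an eigenvector $v=v_0+v_1/w+\dots$ that is holomorphic at infinity, with $v_0\ne0$.
Thus $h=gv$ for large $|w|$, where $g$ is holomorphic and has no zeros. The identity
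\begin{equation}\label{g}
(g'/g)\,v=Lv-v'
\end{equation}
shows that $g'/g=\kappa+\nu/w+O(w^{-2})$. The number $\nu$ is an integer by the argument principle, and
$$
\log|h|=\re(\kappa w)+\nu\log|w|+O(1).
$$

On the other hand, $f=\exp(-i\rho w)\psi$ satisfies
$$
f_x=(U-R)f,\qquad f_t=\big(2\lambda(U-R)+W\big)f .
$$
Hence $\nabla\log|f|\in L^2(\R^2)$ by Lemma \ref{l2}. By the Poincar{\'e} inequality, the mean
oscillation of $\log|f|$ over $r<|w|<4r$ tends to zero as $r\to\infty$. Summation over dyadic annuli gives
$\langle|\log|f||\rangle_r=o(\log r)$. Furthermore $\big|\log|\psi|-\log|h|\big|\le\log|M|$, and
$\langle\log|M|\rangle_r\le\frac14\log r+C$ by (\ref{M}) and Jensen's inequality. Together these estimates give
$$
\big\langle\,\big|\re((\kappa-i\rho)w)+\nu\log|w|\,\big|\,\big\rangle_r\le\Big(\frac14+o(1)\Big)\log r .
$$
It follows that $\kappa=i\rho$ and $|\nu|\le1/4$, so $\nu=0$.

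The first two orders of (\ref{g}) now read
$$
L_0v_0=i\rho v_0,\qquad (L_0-i\rho)v_1+L_1v_0=0 .
$$
The first equation gives $\det L_0=\rho^2$. To the second we apply the spectral projector
$\Pi=\frac12(I+L_0/(i\rho))$ onto $v_0$. The result is $\tr(\Pi L_1)=0$, which proves (\ref{coef}).

\emph{Step 3: a uniform estimate.} After a constant unitary conjugation we have
$L_0=\left(\begin{smallmatrix}i\rho&m\\0&-i\rho\end{smallmatrix}\right)$ with $|m|\le C$. Let $l$ be
the lower left entry of $L_1$. The second identity in (\ref{coef}) gives $|ml|\le C|\rho|$. For $r=|w|\ge r_1$ put
$$
\mu=|\rho|+\frac1r,\qquad d=\frac{\mu}{\mu+|m|},\qquad D=\diag(1,d).
$$
Then $|\rho|/C\le d\le1$ and $|\partial_r d|/d\le1/r$. By (\ref{L}) the entries of $D^{-1}LD$ satisfy
\begin{equation}\label{ent}
\begin{gathered}
|L_{11}-i\rho|\le\frac Cr,\qquad |dL_{12}-dm|\le\frac Cr,\qquad d\,|m|\le\mu,\\
\frac{|L_{21}|}{d}\le\Big(\frac{|l|}{r}+\frac{C}{r^2}\Big)\Big(1+\frac{|m|}{\mu}\Big)\le\frac Cr .
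\end{gathered}
\end{equation}
Let $d_\infty=|\rho|/(|\rho|+|m|)$ and $D_\infty=\diag(1,d_\infty)$. For $r\ge1/|\rho|$ we have
$d_\infty\le d\le2d_\infty$.

Consider the line $w=(\gamma-is)/\rho$, $s\in\R$, where $\gamma\ge\max(1,2r_1)$. By (\ref{ent}), the matrix
$D_\infty^{-1}BD_\infty$ solves on this line the equation of Lemma \ref{l1} with
$$
\Lambda=1,\qquad J=\begin{pmatrix}1&d_\infty m/(i\rho)\\0&-1\end{pmatrix},\qquad
|J|\le\sqrt3,\qquad |E|\le\frac C\gamma .
$$
Fix $\gamma$ so large, independently of $\lambda$, that the lemma applies. Since $B$ is bounded on the
line and $B^2=-\rho^2I$, we get $D_\infty^{-1}BD_\infty=\pm i\rho Y$. Hence $|D^{-1}BD|\le C$ at $w=\gamma/\rho$.

We now move radially from this point to the circle $|w|=r_1$. By (\ref{ent}) and the bound on
$\partial_rd$, the logarithmic derivative of $|D^{-1}BD|$ is at most $C\mu$ in modulus. Moreover
$$
\int_{r_1}^{\gamma/|\rho|}\mu\,dr\le\gamma+\log\frac{\gamma}{r_1|\rho|}.
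$$
Thus $|B|\le C|\rho|^{-N}$ at one point of the circle. Since $L$ is bounded, the same estimate holds
throughout $r_1\le|w|\le2r_1$. By (\ref{M}) this annulus contains a point where $|M|\le C$, and at
that point $|R|\le C|\rho|^{-N}$. The estimate (\ref{trans}) carries this bound to the origin.
\end{proof}

We shall call a traceless solution of (\ref{com}) a \emph{rational Lax matrix} if it is rational in
$\lambda$, has no finite poles other than $\pm i$, and satisfies
$$
R=O(\lambda)\ \ (\lambda\to\infty),\qquad R^2=-(\lambda^2+1)I,\qquad R(\bar\lambda)=-R(\lambda)^* .
$$
Lemmas \ref{l2}--\ref{l4} show that every doubly-localized solution has a rational Lax matrix.

\section{Peregrine and Akhmediev-Peregrine breathers as the only doubly-localized waves}
\subsection{The breathers at large distances}
The rationality of the breathers is well known. We derive it here together with the estimates
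that we need, so that these are available for all elements of $\cB_j$.

Let $\cF$ be the ring of quotients $p_1/p_2$ of polynomials in $(x,t)$ in which $p_2$ is real and
$p_2\ge c_1(1+|z|)^{\deg p_2}$ for some $c_1>0$. Comparison of degrees gives two properties of $f\in\cF$.
If $f=O(|z|^k)$, then $\nabla f=O(|z|^{k-1})$. If $f$ is positive and comparable to $(1+|z|)^k$, then
$1/f\in\cF$. For $|c|=1$ let $v_c=(1,-\bar c)^T$.

\begin{lemma}\label{l5}
Let $u\in\cB_j$. Then $u$ and the Taylor coefficients of $\Phi$ at $\lambda=i$ have entries in $\cF$, and
$u=c+O(1/|z|)$ with $|c|=1$. At $\lambda=i$ the system (\ref{lax}) has a basis of solutions
\begin{equation}\label{basis}
\chi=z^{-j}\big(v_c+O(1/|z|)\big),\qquad \psi=z^{j+1}\big(v_c+O(1/|z|)\big).
\end{equation}
Finally, $n=\partial_x^2\log\Theta$ with a positive $\Theta\in\cF$ such that
$\Theta=|z|^{j(j+1)}(1+O(1/|z|))$.
\end{lemma}
\begin{proof}
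For $u=c$ we have $\Phi=I\cos\rho w+U\rho^{-1}\sin\rho w$ with $w=x+2\lambda t$. Its Taylor coefficients at $\lambda=i$
are polynomials, and $\Phi(i)=I+zU(i)$. The vector $v_c$ spans both the kernel and the range of
$U(i)$. This proves the case $j=0$, with $\Theta=1$.

Assume the lemma for $j$. Up to a constant factor, an unbounded solution at $\lambda=i$ is
$\varphi=\psi+a\chi$ with $a\in\C$. Hence $|\varphi|^2=2|z|^{2j+2}(1+O(1/|z|))$. It follows that $P$ has entries in $\cF$
and that $P_{12}=-c/2+O(1/|z|)$. Thus $\hat u\in\cF$ and $\hat u=\hat c+O(1/|z|)$ with $\hat c=-c$.
The new fundamental matrix is $G\Phi\,G(0,0)^{-1}$, so its Taylor coefficients have entries in $\cF$.
By (\ref{inc}) we can take $\hat\Theta=\Theta|\varphi|^2/2$.

Put $k=j+1$. Since $v_c^\perp=c\,v_{\hat c}$, a constant multiple of the solution (\ref{back}) has the form
$y=z^{-k}(v_{\hat c}+O(1/|z|))$. A second solution, whose determinant with $y$ is one, can be written as
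$gy+y^\perp/|y|^2$ with a scalar $g$. From (\ref{lax}) and (\ref{herm}) at $\lambda=i$ we find
\begin{align*}
g_x&=\frac{2y^*\sigma_3y^\perp}{|y|^4}=-\frac{4\bar y_1\bar y_2}{|y|^4}
=\hat c\,z^{2k}+O(|z|^{2k-1}),\\
g_t&=\frac{4iy^*\hat Qy^\perp}{|y|^4}=\frac{4i(\hat u\bar y_1^2+\bar{\hat u}\bar y_2^2)}{|y|^4}
=2i\hat c\,z^{2k}+O(|z|^{2k-1}).
\end{align*}
Therefore $g=\hat c\,z^{2k+1}/(2k+1)+O(|z|^{2k})$. A constant multiple of the second solution is then
$z^{k+1}(v_{\hat c}+O(1/|z|))$, as required.
\end{proof}

By (\ref{basis}), the bounded solutions at $\lambda=i$ are the multiples of $\chi$. For $j\ge1$ the
transformation by means of $\chi$ leads back to $\cB_{j-1}$, by (\ref{back}). For $j=0$ it leads from $c$ to $-c$.
Consequently \emph{every transformation (\ref{darb}) maps the union of the sets $\cB_j$ into itself,
and it changes the order by at most one.}

\subsection{Classification of the doubly-localized solutions and the sharp bound for their height}
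We can now state the main result. Its new content is the implication from localization to
membership in the hierarchy in part (a). For explicitly constructed breathers, the triangular numbers
in (b) and the height $2j+1$ in (c) are known from \cite{aa} and \cite{wywh}. Part (a) makes them
properties of all doubly-localized solutions.

\begin{theorem}
{\rm (a)} A solution of Eq.~(\ref{nse}) is doubly-localized if and only if it belongs to $\cB_j$ for some
$j\ge0$. In particular, every doubly-localized solution is a rational function of $x$ and $t$.

{\rm (b)} The order $j$ is determined by each of the relations
\begin{equation}\label{quant}
\iint_{\R^2}(|u|^2-1)^2\,dx\,dt=\iint_{\R^2}|u_x|^2\,dx\,dt=2\pi j(j+1),
\end{equation}
\begin{equation}\label{tail}
|u|^2-1=-j(j+1)\re\frac1{(x+2it)^2}+O(|z|^{-3}).
\end{equation}

{\rm (c)} Every doubly-localized solution satisfies
\begin{equation}\label{sharp}
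\max_{\R^2}|u|^2\le1+\frac2\pi\iint_{\R^2}(|u|^2-1)^2\,dx\,dt .
\end{equation}
For each order, equality holds for exactly one solution, up to translations and a constant phase.
\end{theorem}
\begin{proof}
(a) Let $u\in\cB_j$. By Lemma \ref{l5}, $u$ is smooth and bounded, and $u_x$ and $n$ are $O(|z|^{-2})$.
Hence $u$ is doubly-localized.

Conversely, let $u$ be doubly-localized and let $R$ be its rational Lax matrix. We remove the poles
of $R$ one order at a time, as in the factorization of rational loops into simple factors \cite{tu}.
The order $m$ of the pole at $i$ does not depend on $(x,t)$, because $R=\Phi R(0,0)\Phi^{-1}$.
Suppose that $m\ge1$. The leading Laurent coefficient is nilpotent, since $R^2$ is regular. Choose
$\varphi_0\ne0$ in its kernel at the origin. Then $\varphi=\Phi(x,t,i)\varphi_0$ spans its kernel at every point.

We apply (\ref{darb}) with this $\varphi$. As $G(\bar\lambda)^*=G(\lambda)^{-1}$, the matrix
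$\hat R=GRG^{-1}$ is a rational Lax matrix for $\hat u$. Let $b=(\lambda-i)/(\lambda+i)$. In the
orthonormal basis $\varphi/|\varphi|$, $\varphi^\perp/|\varphi|$ we have
$$
R=\begin{pmatrix}r_{11}&r_{12}\\r_{21}&-r_{11}\end{pmatrix},\qquad
\hat R=\begin{pmatrix}r_{11}&b\,r_{12}\\r_{21}/b&-r_{11}\end{pmatrix}.
$$
The pole of $r_{12}$ at $i$ has order exactly $m$, and that of $r_{11}$ has order at most $m-1$. The identity
$r_{12}r_{21}=-\rho^2-r_{11}^2$ then gives $r_{21}=O(|\lambda-i|^{2-m})$. Hence the pole of $\hat R$ at $i$
has order at most $m-1$. By symmetry the same is true at $-i$.

After at most $m$ steps we reach a solution $u_*$ whose rational Lax matrix is a polynomial
$\lambda R_1+R_0$. The terms of order $\lambda^2$ in $R_x=[U,R]$ and in $R^2=-\rho^2I$ give
$[\sigma_3,R_1]=0$ and $R_1^2=-I$. Changing the sign of $R$ if necessary, we have $R_1=-i\sigma_3$.
The terms of order $\lambda$ give $[\sigma_3,R_0-Q]=0$ and $\tr(\sigma_3R_0)=0$, so $R=U$. Now
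$R_x=[U,R]=0$ shows that $u_*$ does not depend on $x$, and $R^2=-\rho^2I$ shows that $|u_*|=1$. By
Eq.~(\ref{nse}), $u_*$ is constant, that is, $u_*\in\cB_0$.

By (\ref{back}), $u$ is recovered from $u_*$ by finitely many transformations (\ref{darb}).
These preserve the union of the sets $\cB_j$, which proves (a).

(b) Let $F=\log\Theta$. By Lemma \ref{l5}, $F=j(j+1)\log|z|+O(1/|z|)$. This expansion may be
differentiated, because $\Theta-|z|^{j(j+1)}\in\cF$. The identity $n=F_{xx}$ then gives (\ref{tail}).

With $p=\im(\bar uu_x)$, Eq.~(\ref{nse}) implies the conservation laws
\begin{gather*}
n_t=-2p_x,\qquad 2p_t=\big(n_{xx}+4n+2n^2-4|u_x|^2\big)_x,\\
\big(|u_x|^2-n^2\big)_t=2\big(\re(\bar u_xu_t)\big)_x .
\end{gather*}
We integrate the first two in $x$ from infinity. This gives $F_{xt}=-2p$ and then
\begin{equation}\label{F}
F_{tt}+4F_{xx}+F_{xxxx}=4|u_x|^2-2n^2 .
\end{equation}
By the third law, $\int(|u_x|^2-n^2)\,dx$ does not depend on $t$. It tends to zero as $t\to\infty$, so it
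vanishes. Hence the right-hand side of (\ref{F}) has the integral $2\iint n^2$.

In the coordinates $(x,2t)$ we have $F_{tt}+4F_{xx}=4\Delta F$, and the area element is $2\,dx\,dt$. By the
divergence theorem, the integral of the left-hand side of (\ref{F}) is
$$
2\lim_{r\to\infty}\oint_{|z|=r}\partial_rF\,|dz|=4\pi j(j+1).
$$
This proves (\ref{quant}).

(c) Let $u$ be obtained from the constant $c$ in $j$ steps. By (\ref{inc}), $|u|\le2j+1$. Since
$(2j+1)^2=1+4j(j+1)$, the inequality (\ref{sharp}) follows from (\ref{quant}). For $j\ge1$ the maximum is
attained, because $|u|\to1$ at infinity and $|u|>1$ somewhere by (\ref{tail}).

Suppose that $|u|=2j+1$ at some point. Then at this point $4P_{12}=2c$ in every step, which forces
$$
P=\frac12\begin{pmatrix}1&c\\ \bar c&1\end{pmatrix}.
$$
A solution of (\ref{lax}) is determined by its value at one point. Hence all the steps, and
therefore $u$, are determined by $c$ and the point. Conversely, $j$ transformations with this value of
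$P$ at a given point produce a solution of order at most $j$ and of height at least $2j+1$. By the bound
just proved, its order is exactly $j$.
\end{proof}

The solutions that give equality in (\ref{sharp}) are the fundamental breathers. For $j=1$ and $j=2$
they are the two waves of heights three and five discussed in \cite{vch}.

The theorem answers the questions raised in the Introduction. Since $\mathcal I(u)=4\pi j(j+1)$, a
bounded smooth solution with $\mathcal I(u)<8\pi$ is the uniform wavetrain. One with
$0<\mathcal I(u)<24\pi$ is the Peregrine breather (\ref{pere}), up to translation and phase. In particular
the Peregrine breather is the unique minimizer of $\mathcal I$ among the nonconstant bounded smooth solutions.
By (\ref{tail}), no nonconstant doubly-localized solution has an excess intensity that is
$o(|z|^{-2})$. Exponentially localized rogue waves of the NSE therefore do not exist.

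In the physical variables (\ref{scale}), every doubly-localized modulation of a wavetrain of amplitude
$a_0$ satisfies
$$
\iint\big(|A|^2-a_0^2\big)^2\,dX\,dT=\frac{4\sqrt2\,\pi a_0}{\omega_0k_0^4}\,j(j+1),\qquad
\max|A|\le(2j+1)\,a_0
$$
for an integer $j\ge0$. The fundamental breathers up to $j=5$ have been generated in water tanks
\cite{cha,cho}. Within the NSE model they are thus the highest of all doubly-localized waves with the same
value of this integral. The theorem does not cover disturbances for which the integral (\ref{loc}) diverges,
such as the periodic breathers. Its proof depends on the linear system (\ref{lax}), and it makes no
statement about the Dysthe equation \cite{dys}.

\end{document}
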